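# Staircase Surrogate Flows: Optimal Multi-Resolution Quantization and Submodular Labeling in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic method, Staircase Surrogate Flow (SSF), for minimizing a sum of $m$ submodular terms of bounded arity whose variables take $n$ ordered values. For polynomially bounded integer costs it finds a global minimizer in time $(mn)^{1+o(1)}$, which is optimal up to the $o(1)$ in the exponent. Even for pairwise terms, the known exact reductions use $\Theta(mn^2)$ arcs. As a consequence, an optimal multi-resolution scalar quantizer with $K$ interval cells for a source with $N$ atoms can be designed in time $(KN)^{1+o(1)}$. This improves the quadratic bound of Dumitrescu and Wu by a polynomial factor whenever $K\le N^{1-\delta}$ for a fixed $\delta>0$. The method also removes a factor of $n$ from exact inference in Markov random fields with convex priors and arbitrary data terms.

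## 1 Introduction

Scalar quantization replaces a real-valued source by a small set of codewords. For a source with $N$ atoms, an optimal quantizer with $K$ cells can be found in time $O(KN)$ (Wu, 1991), and even in time $O(N\log N)$ (Chi and Lian, 2026). Progressive coding asks for more. Each additional bit must split every cell in two, and the distortion is averaged over all $R=\log_2K$ resolutions. The best bound we know for this problem with general $R$ is $O(RN^2)$ (Dumitrescu and Wu, 2004). In this paper we show that the nested problem can be solved almost as fast as the classical single-resolution one.

We work in a more general setting. There are $p$ variables $x_1,\dots,x_p$ with values in $[n]=\{1,\dots,n\}$, and the goal is to minimize

$$E(x)=\sum_{e=1}^m f_e(x_{V_e}). \tag{1}$$

Each term depends on a set $V_e$ of at most $r$ variables and is *submodular*:

$$f_e(x\wedge y)+f_e(x\vee y)\le f_e(x)+f_e(y). \tag{2}$$

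Here $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. Every unary function satisfies (2), so $E$ need not be convex in any variable. For two variables, (2) is the Monge property. In quantization, the variables are the cell boundaries and each cell contributes one term.

If the terms form a path, matrix searching solves (1) in time $O(mn)$. Nested cells create many cycles, as do the pixel grids of image analysis. The standard exact method for such graphs is a reduction to minimum cut, with one arc for each nonzero mixed second difference of each term. Already for $(x_u-x_v)^2$, this gives $(n-1)^2$ arcs. Faster flow algorithms cannot remove this quadratic dependence, because it comes from the size of the network.

SSF never builds that network. We prove that every nonnegative submodular term of bounded arity has a lower bound that is a cut function with about $n$ arcs and is accurate up to a logarithmic factor. This surrogate can be found with about $n$ evaluations of the term. A maximum flow for the surrogates yields a correction to the original terms, and polylogarithmically many corrections give an exact solution. As far as we know, SSF is the first exact algorithm for (1) whose running time is almost linear in both $m$ and $n$, even for $r=2$.

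**Structure of the paper.** Section 2 describes SSF. Section 3 states the general guarantee and its consequences for quantization and Markov random fields. Section 4 discusses limitations. All proofs are in the appendix.

**Relevant literature.** Muresan and Effros (2008) treat quantizer design for networks as a segmentation problem. Dumitrescu and Wu (2004) use the Monge property to obtain the $O(RN^2)$ bound above. For a fixed number of variables, the multidimensional array search of Aggarwal and Park (1988) is nearly linear in $n$, but it loses a logarithmic factor for every variable.

Cut reductions for (1) were given by Ishikawa (2003) and Ahuja et al. (2004) for convex functions of differences, and by Schlesinger and Flach (2006) for general Monge terms. Combined with almost linear time maximum flow (Chen et al., 2022; van den Brand et al., 2023), they take time $(mn^2)^{1+o(1)}$. Networks with $O(mn)$ arcs are known for special terms such as $|x_u-x_v|$ (Hochbaum, 2001). Ajanthan et al. (2016) reduce the memory for general Monge terms to $O(mn)$, without a comparable time bound. The first-order methods of Bach (2019) and Axelrod et al. (2020) allow arbitrary arity, but their cost is polynomial in the inverse accuracy.

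The closest work is that of Axiotis et al. (2021). They minimize sums of submodular set functions by repeatedly replacing each term with a cut function and computing a flow. Our outer iteration follows theirs. They rely on the cut approximation of Devanur et al. (2013). Applied to the binary encoding of $n$ labels, that approximation has $\Theta(n^2)$ arcs per term and a guarantee of order $n^2$. Our contribution is to reduce these to nearly linear and logarithmic, respectively, and to construct the surrogate in nearly linear time. Lemma A.3 adapts the uncrossing argument of Devanur et al. to ordered labels. Lemma A.4 is a weighted version, for quadrants, of the approximate levels used in computational geometry (Matoušek, 1990).

**Notation.** We write $u_+=\max\{u,0\}$. A function is *separable* if it is a sum of unary functions. The arity $r$ is fixed, and implied constants may depend on it. We assume $n\ge2$ and $|f_e|\le U$ for an integer $U\ge1$, and we set $L=\log(2mnU)$. Evaluations of a term, arithmetic operations and comparisons have unit cost. For integer inputs, every number used has $O(L)$ bits.

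## 2 Methodology

Let $H$ be the least positive integer with $3^H\ge38r^4m^2UH$, so that $H=O(L)$. Put

$$\Gamma=3^H,\qquad Q=19r^4mH,\qquad \alpha=9r^2H.$$

These choices ensure that

$$2mUQ\le\Gamma\qquad\text{and}\qquad 2\alpha r^2m<Q\le\Gamma. \tag{3}$$

We minimize the rescaled objective $F=\sum_eQ(f_e+U)$, which takes values in $[0,\Gamma]$.

For each term $e$ and variable $v\in V_e$, SSF stores an integer table $\varphi_{e,v}:[n]\to\mathbb Z$. The tables define

$$g_e=Q(f_e+U)-\sum_{v\in V_e}\varphi_{e,v},\qquad h_v=\sum_{e:\,v\in V_e}\varphi_{e,v},\qquad B=\sum_v\min h_v. \tag{4}$$

Thus $F=\sum_eg_e+\sum_vh_v$. The algorithm keeps every residual term $g_e$ nonnegative, so that $B\le\min F$, and it raises $B$ in each round.

A round uses a network with nodes $(v,i)$ for $v\in[p]$ and $i\in[n+1]$. All nodes $(v,1)$ are identified with the source, and all nodes $(v,n+1)$ with the sink. The *cut of a labeling* $x$ has source side $\{(v,i):i\le x_v\}$. An arc $(a,s)\to(b,t+1)$ leaves this side exactly when $x_a\ge s$ and $x_b\le t$.

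> **Algorithm 1. Staircase Surrogate Flow.**
>
> **Input:** Evaluation access to $f_1,\dots,f_m$.
>
> Set all $\varphi_{e,v}$ to zero, and repeat the following steps.
>
> 1. *(Surrogate step)* For each $e$, obtain a list of arcs $\mathcal A_e$ by applying Algorithm 2 to $g_e$.
> 2. *(Flow step)* Form a network from all these arcs. For each $v\in[p]$ and $i\in[n]$, add a forward arc $(v,i)\to(v,i+1)$ of capacity $h_v(i)-\min h_v$ and a backward arc $(v,i+1)\to(v,i)$ of capacity $\Gamma+1$. Compute an integral maximum flow, its value $\Phi$, and a labeling $\hat x$ whose cut is minimum.
> 3. If $\Phi\le r^2m$, stop.
> 4. *(Correction step)* For every arc $(a,s)\to(b,t+1)$ in $\mathcal A_e$ carrying flow $y$, add $y\mathbf 1\{i\ge s\}$ to $\varphi_{e,a}(i)$ and subtract $y\mathbf 1\{i\ge t+1\}$ from $\varphi_{e,b}(i)$, for all $i\in[n]$.
>
> **Output:** The labeling $\hat x$.

The surrogate is built from two-dimensional projections of a term. For a nonnegative submodular function $g$ on $[n]^V$, and for $a,b\in V$, possibly equal, define the *shadow*

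$$w_{ab}(s,t)=\min_{y\in[n]^V}\bigl\{g(y)+\Gamma(s-y_a)_++\Gamma(y_b-t)_+\bigr\},\qquad s,t\in[n]. \tag{5}$$

It is nondecreasing in $s$ and nonincreasing in $t$. Its level sets are therefore described by the nondecreasing staircases

$$\tau_{ab\ell}(s)=\max\{t\in[n]:w_{ab}(s,t)\ge3^\ell\},$$

where the maximum of the empty set is $0$.

> **Algorithm 2. Staircase surrogate.**
>
> **Input:** Evaluation access to a nonnegative submodular $g$ on $[n]^V$, with $|V|\le r$.
>
> For all $a,b\in V$ and $\ell=0,\dots,H-1$:
>
> 1. Compute $\tau_{ab\ell}$ and $\tau_{ab,\ell+1}$ as in Lemma A.5, and set $t^*=0$.
> 2. For $s=1,\dots,n$: if $\tau_{ab,\ell+1}(s)>t^*$, set $t^*=\tau_{ab\ell}(s)$ and create an arc $(a,s)\to(b,t^*+1)$ of capacity $\lfloor3^\ell/(r^2H)\rfloor$.
>
> **Output:** The list of arcs created.

**Computational complexity of SSF.** Algorithm 2 creates at most $r^2Hn$ arcs. A single value of a shadow is itself a minimization problem. However, all $n$ values along a nondecreasing staircase can be computed together in nearly linear time, so the shadows are never tabulated. With prefix sums, the correction step takes time linear in the size of the network.

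**Accuracy.** Let $G(x)$ be the total capacity of the arcs from Algorithm 2 that leave the cut of $x$. Proposition B.1 shows that, for every $x$,

$$G(x)\le g(x)\qquad\text{and}\qquad\min\{g(x),\Gamma\}\le\alpha\,(G(x)+r^2). \tag{6}$$

The first inequality keeps the residual terms nonnegative. The second ensures that each correction closes at least a $1/(2\alpha)$ fraction of the gap $\min F-B$.

**Remark 2.1 (Rebuilding the surrogate).** The error in (6) is relative to the current residual term, apart from rounding. As the gap shrinks, the residual terms become small at every near-optimal labeling. Successive surrogates therefore resolve these labelings more finely while obeying the same size bound.

## 3 Main Results

We first give the guarantee for the general problem and then apply it to two models.

**Assumption 3.1.** Each term in (1) is submodular, depends on at most $r$ variables, and takes real values in $[-U,U]$. Every variable occurs in some term.

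### 3.1 Submodular terms of bounded arity

**Theorem 3.2.** *Under Assumption 3.1, Algorithm 1 returns a labeling $\hat x$ with $E(\hat x)<\min E+1$. In particular, $\hat x$ is a global minimizer if the terms are integer valued. The algorithm uses $O(mnL^{r+4})$ evaluations and other operations, together with $O(L^2)$ maximum flow computations on networks with $O(mnL)$ arcs. It can be implemented deterministically in time*

$$(mn)^{1+o(1)}\log^{O(1)}(2U).$$

The proof is in Appendix B. Dividing the terms by $\varepsilon\in(0,1]$ gives additive error less than $\varepsilon$, with $\log(2U/\varepsilon)$ in place of $\log(2U)$.

**Proposition 3.3.** *Any algorithm that minimizes (1) with probability at least $2/3$ needs at least $mn/6$ evaluations in the worst case, even for $U=1$.*

**Remark 3.4.** Proposition 3.3, proved in Appendix D, shows that the exponents of $m$ and $n$ in Theorem 3.2 are optimal. The full tables of the terms have up to $mn^r$ entries, of which SSF reads only about $mn$. The terms need not be exactly representable by cuts, a property that can fail already for four binary variables (Živný et al., 2009).

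### 3.2 Multi-resolution scalar quantization

**Assumption 3.5 (Source).** The source has integer atoms $\xi_1<\dots<\xi_N$ with nonnegative integer masses $\pi_1,\dots,\pi_N$. The resolutions have nonnegative integer weights $\omega_1,\dots,\omega_R$. All these numbers are at most $U$ in absolute value. The set $\mathcal Y$ of available codewords is $\mathbb Z$ or $\mathbb R$.

The distortion of the cell containing atoms $a+1,\dots,b$ is

$$c(a,b)=\min_{y\in\mathcal Y}\sum_{i=a+1}^b\pi_i(\xi_i-y)^2,\qquad0\le a\le b\le N.$$

Let $K=2^R$. A multi-resolution quantizer with interval cells is a sequence $0=t_0\le t_1\le\dots\le t_K=N$. Resolution $\rho$ uses every $2^{R-\rho}$-th boundary, and the total distortion is

$$\mathcal D(t)=\sum_{\rho=1}^R\omega_\rho\sum_{j=1}^{2^\rho}c\bigl(t_{(j-1)2^{R-\rho}},\,t_{j2^{R-\rho}}\bigr). \tag{7}$$

**Theorem 3.6.** *Suppose that Assumption 3.5 holds. If $\mathcal Y=\mathbb Z$, a global minimizer of (7) can be computed deterministically in time*

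$$(KN)^{1+o(1)}\log^{O(1)}(2U).$$

*If $\mathcal Y=\mathbb R$, a quantizer within $\varepsilon\in(0,1]$ of the optimum can be computed in time $(KN)^{1+o(1)}\log^{O(1)}(2U/\varepsilon)$.*

The proof is in Appendix C.

**Remark 3.7.** For polynomially bounded inputs, this matches the $O(KN)$ single-resolution bound of Wu (1991) up to a subpolynomial factor. It is polynomially faster than $O(RN^2)$ whenever $K\le N^{1-\delta}$. The same proof applies to any nonnegative, efficiently evaluable cell distortion that vanishes on empty cells and satisfies the quadrangle inequality (12). It also applies to any prescribed pattern of refinement.

### 3.3 Markov random fields with convex priors

**Assumption 3.8 (Convex prior).** A graph has $p$ vertices and $q$ edges. Each vertex has an arbitrary integer data term $D_v$ on $[n]$. Each edge has an integer-valued convex function $\psi_{uv}$ on $\{1-n,\dots,n-1\}$. All values lie in $[-U,U]$.

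**Theorem 3.9.** *Under Assumption 3.8, a global minimizer of*

$$\sum_vD_v(x_v)+\sum_{uv}\psi_{uv}(x_u-x_v)$$

*can be computed deterministically in time $((p+q)n)^{1+o(1)}\log^{O(1)}(2U)$.*

The proof is in Appendix D.

**Remark 3.10.** This is the model of Ishikawa (2003), whose network has $\Theta(qn^2)$ edge arcs for strictly convex priors. By Theorem 3.9, every convex prior costs almost the same as the total variation prior $|x_u-x_v|$. No convexity of the data terms is needed, so multimodal likelihoods and nonconvex robust losses are allowed.

## 4 Discussion

We have shown that submodular labeling with terms of bounded arity takes almost linear time in the number of terms and the number of labels. This removes the quadratic dependence on the alphabet size from multi-resolution quantizer design and from exact inference with convex priors.

There are several limitations. The running time depends polylogarithmically on the range of the costs, so it is not strongly polynomial. The power of the logarithm grows with the arity, and we do not know whether a single submodular function on $[n]^p$ can be minimized in time $\mathrm{poly}(p)\,n^{1+o(1)}$. For quantization, we optimize over interval cells, and we gain nothing over the quadratic algorithm when $K$ is comparable to $N$. Finally, the results are asymptotic and rely on almost linear time flow algorithms. We report no numerical experiments.

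---

# Appendix

1. Appendix A establishes the properties of shadows and staircases.
2. Appendix B proves Theorem 3.2.
3. Appendix C proves Theorem 3.6.
4. Appendix D proves Theorem 3.9 and Proposition 3.3.

Besides max-flow min-cut duality, we use one external result (van den Brand et al., 2023). In a directed network with $M$ arcs and integer capacities at most $W$, an integral maximum flow can be computed deterministically in time $M^{1+o(1)}\log(2W)$.

## A Fundamental lemmas

Throughout, a *box* is a product of integer intervals.

**Lemma A.1 (Closure).** *The following functions on a box are submodular.*

**a.** *Separable functions, and sums of submodular functions.*

**b.** *The function $\psi(u(x_a)-u'(x_b))$, where $a\ne b$, $\psi$ is convex, and $u,u'$ are nondecreasing.*

**c.** *The function $z\mapsto\min_yJ(y,z)$, where $J$ is submodular.*

*Proof.* Part **a** is immediate, since separable functions satisfy (2) with equality.

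For **b**, if $(x_a,x_b)$ and $(y_a,y_b)$ are comparable, then (2) is an equality. Otherwise, the arguments of $\psi$ at $x\wedge y$ and $x\vee y$ lie between its arguments at $x$ and $y$, and have the same sum. Convexity gives (2).

For **c**, let $y,y'$ be minimizers for $z,z'$. Use $y\wedge y'$ as a candidate for $z\wedge z'$ and $y\vee y'$ as a candidate for $z\vee z'$, and apply (2) to $J$. ∎

The next lemma is a simple form of the array search of Aggarwal and Park (1988).

**Lemma A.2 (Slice minima).** *Fix $d\ge1$. Let $J$ be submodular on $I_1\times\dots\times I_d$, where $|I_j|\le n$, and put $\sigma=\sum_j|I_j|$. A minimizer of $J$ on each slice $\{x_1=i\}$, $i\in I_1$, can be found with a total of $O(\sigma\log^{d-1}(2n))$ evaluations and other operations.*

*Proof.* We use induction on $d$. For $d=1$, evaluate every point.

For $d>1$, let $i$ be a median of $I_1$. Find a minimizer $y$ on the slice $\{x_1=i\}$ by applying the induction hypothesis to that slice and taking the best of the resulting points.

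Let $x$ be a minimizer on a slice $\{x_1=i'\}$ with $i'>i$. The point $x\wedge y$ lies in the slice of $y$, so $J(x\wedge y)\ge J(y)$. Submodularity then gives $J(x\vee y)\le J(x)$. Hence every slice above $i$ has a minimizer in the sub-box $\{x\ge y,\ x_1>i\}$. Similarly, every slice below $i$ has a minimizer in $\{x\le y,\ x_1<i\}$. Recurse on these two sub-boxes.

The recursion has depth $O(\log(2n))$. At any depth there are at most $|I_1|$ sub-boxes. In each coordinate their sides are ordered, and consecutive sides share at most one point. The sum of all side lengths at that depth is therefore at most $\sigma+d|I_1|\le(d+1)\sigma$. By induction, each depth costs $O(\sigma\log^{d-2}(2n))$. ∎

**Lemma A.3 (Shadows).** *Let $g\ge0$ be submodular on $[n]^V$. Each shadow $w_{ab}$ is nonnegative, submodular, nondecreasing in $s$ and nonincreasing in $t$. For every $x\in[n]^V$,*

$$w_{ab}(x_a,x_b)\le g(x)\qquad\text{and}\qquad\min\{g(x),\Gamma\}\le\sum_{a,b\in V}\min\{w_{ab}(x_a,x_b),\Gamma\}. \tag{8}$$

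*Proof.* The expression minimized in (5) is submodular in $(y,s,t)$ by Lemma A.1**a** and **b**. Part **c** shows that $w_{ab}$ is submodular. Nonnegativity and monotonicity follow from the definition. Taking $y=x$ gives the first inequality in (8).

The second inequality is trivial if some $w_{ab}(x_a,x_b)$ is at least $\Gamma$. Otherwise, let $y^{ab}$ attain the minimum defining $w_{ab}(x_a,x_b)$. Since $g\ge0$, both penalties vanish at $y^{ab}$. Thus

$$y^{ab}_a\ge x_a,\qquad y^{ab}_b\le x_b,\qquad g(y^{ab})=w_{ab}(x_a,x_b).$$

For each $a$, the point $\bigwedge_{b\in V}y^{ab}$ is at most $x$ in every coordinate, and its $a$-th coordinate equals $x_a$. Therefore

$$x=\bigvee_{a\in V}\ \bigwedge_{b\in V}y^{ab}.$$

By (2) and nonnegativity, each of $g(u\wedge v)$ and $g(u\vee v)$ is at most $g(u)+g(v)$. Applying this repeatedly gives $g(x)\le\sum_{a,b}g(y^{ab})$. ∎

**Lemma A.4 (One level).** *Fix $a,b,\ell$, and write $w=w_{ab}$ and $\lambda=3^\ell$. Let $(a,s_k)\to(b,t_k+1)$, for $k=1,2,\dots$, be the arcs that Algorithm 2 creates for this triple, in order. Put*

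$$\nu(s,t)=\#\{k:s_k\le s,\ t_k\ge t\}.$$

*Then, for all $s,t\in[n]$:*

**a.** *If $w(s,t)\ge3\lambda$, then $\nu(s,t)\ge1$.*

**b.** *$\lambda\,\nu(s,t)\le w(s,t)$.*

*Proof.* **Step 1.** Since $\tau_{ab\ell}\ge\tau_{ab,\ell+1}$, the scan has $t^*\ge\tau_{ab,\ell+1}(s)$ after it processes $s$. If $w(s,t)\ge3\lambda$, this gives $t^*\ge t\ge1$. So an arc has been created by then, and the most recent one is counted by $\nu(s,t)$. This proves **a**.

**Step 2.** Extend $w$ by zero when $s=0$ or $t=n+1$. For $s,t\in[n]$, define

$$\mu(s,t)=w(s,t)-w(s-1,t)-w(s,t+1)+w(s-1,t+1).$$

For $s>1$ and $t<n$, this is nonnegative by submodularity. In the remaining cases it is nonnegative because $w$ is monotone and nonnegative. Regard $\mu$ as a measure on $[n]^2$. Telescoping gives

$$w(s,t)=\mu([1,s]\times[t,n]).$$

**Step 3.** Both sequences $s_k$ and $t_k$ are strictly increasing. Since $t_k=\tau_{ab\ell}(s_k)$,

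$$w(s_k,t_k)\ge\lambda\qquad\text{and}\qquad w(s_k,t_k+1)<\lambda.$$

For $k\ge2$, the rule for creating an arc also gives $w(s_k,t_{k-1}+1)\ge3\lambda$.

Consider the rectangle $P_k=(s_{k-1},s_k]\times(t_{k-1},t_k]$. It is obtained from $[1,s_k]\times(t_{k-1},n]$ by removing $[1,s_{k-1}]\times(t_{k-1},n]$ and $[1,s_k]\times(t_k,n]$. The first of these three sets has measure at least $3\lambda$, and each of the other two has measure less than $\lambda$. Hence $\mu(P_k)\ge\lambda$.

**Step 4.** If $\nu(s,t)>0$, the indices it counts form an interval $\{i,\dots,j\}$. The rectangles

$$[1,s_i]\times[t_i,n],\quad P_{i+1},\ \dots,\ P_j$$

have disjoint ranges in the first coordinate, and all lie inside $[1,s]\times[t,n]$. Each has measure at least $\lambda$. Therefore $w(s,t)\ge(j-i+1)\lambda$, which proves **b**. ∎

**Lemma A.5 (Computing a staircase).** *For given $a,b,\ell$, all values of $\tau=\tau_{ab\ell}$ can be computed with $O(n\log^{r+1}(2n))$ evaluations of $g$ and other operations.*

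*Proof.* Let $t:[n]\to[n]$ be nondecreasing. By Lemma A.1, the function

$$(s,y)\longmapsto g(y)+\Gamma(s-y_a)_++\Gamma(y_b-t(s))_+$$

is submodular in at most $r+1$ variables. Its minimum on the slice indexed by $s$ is $w_{ab}(s,t(s))$. Lemma A.2 computes all $n$ of these values at a total cost of $O(n\log^r(2n))$.

Now determine the binary digits of all the numbers $\tau(s)$ together, starting from the most significant. When digit $j$ is reached, we know

$$u(s)=2^{j+1}\lfloor\tau(s)/2^{j+1}\rfloor,$$

which is nondecreasing because $\tau$ is. Digit $j$ equals one exactly when $u(s)+2^j\le n$ and $w_{ab}(s,u(s)+2^j)\ge3^\ell$. The first paragraph, with $t(s)=\min\{n,u(s)+2^j\}$, decides this for all $s$. There are $O(\log(2n))$ digits. ∎

## B Submodular terms of bounded arity

*Proof of Theorem 3.2.* Initially $g_e\ge0$ for all $e$, and $B=0$. By Proposition B.2 below, $g_e\ge0$ and $B\ge0$ hold in every round. Write $\Delta=\min F-B$, so that $0\le\Delta\le\Gamma$.

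**Step 1. Correctness.** When the algorithm stops, $\Phi\le r^2m$. Proposition B.2**b** and (3) give

$$\min\{F(\hat x)-B,\Gamma\}\le2\alpha r^2m<Q\le\Gamma.$$

Hence $F(\hat x)<B+Q\le\min F+Q$. Dividing by $Q$ gives $E(\hat x)<\min E+1$.

**Step 2. Number of rounds.** If the algorithm does not stop, then $\Phi>r^2m$. Proposition B.2**a** and **b** give

$$1\le\Phi\le\Delta\le\min\{F(\hat x)-B,\Gamma\}\le2\alpha\Phi.$$

By part **c**, the next gap is at most $(1-1/(2\alpha))\Delta$. There are therefore at most $2\alpha\ln\Gamma+2=O(L^2)$ rounds.

**Step 3. Running time.** By (4), an evaluation of $g_e$ requires one evaluation of $f_e$ and at most $r$ table lookups. By Proposition B.1, the surrogate step costs $O(mnL^{r+2})$ per round. Since $p\le rm$, the network has $O(mnL)$ arcs, and building it and correcting the tables also cost $O(mnL)$. The total outside the flow computations is $O(mnL^{r+4})$.

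Surrogate capacities are integers of size at most $\Gamma$. In one round, a table entry therefore changes by an integer of size at most $2r^2Hn\Gamma$. All table entries and capacities thus have $O(L)$ bits. The stated flow algorithm gives total time $(mn)^{1+o(1)}L^{O(1)}$, which is the claimed bound. ∎

**Proposition B.1 (Sparse surrogate).** *Let $g\ge0$ be submodular on $[n]^V$, with $|V|\le r$. Algorithm 2 creates at most $r^2Hn$ arcs, using $O(Hn\log^{r+1}(2n))$ evaluations and other operations. Their cut function $G$ satisfies (6).*

*Proof.* The size bound is immediate, and the cost follows from Lemma A.5.

Let $\nu_{ab\ell}$ be the counting function of Lemma A.4. Then $G=\sum_{a,b}G_{ab}$, where

$$G_{ab}(x)=\sum_{\ell=0}^{H-1}\Bigl\lfloor\frac{3^\ell}{r^2H}\Bigr\rfloor\nu_{ab\ell}(x_a,x_b).$$

Lemma A.4**b** and (8) give $G_{ab}(x)\le w_{ab}(x_a,x_b)/r^2\le g(x)/r^2$. Summing over $a,b$ proves $G\le g$.

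For the other inequality, put $u=\min\{w_{ab}(x_a,x_b),\Gamma\}$. If $u\ge3$, choose $\ell\in\{0,\dots,H-1\}$ with $3^{\ell+1}\le u<3^{\ell+2}$. Lemma A.4**a** gives $\nu_{ab\ell}(x_a,x_b)\ge1$, and so

$$G_{ab}(x)+1\ge\frac{3^\ell}{r^2H}\ge\frac u\alpha.$$

If $u<3$, then $G_{ab}(x)+1\ge u/\alpha$ holds because $\alpha\ge9$. Summing over $a,b$ and applying (8) completes the proof. ∎

**Proposition B.2 (One round).** *Suppose that $g_e\ge0$ for all $e$ and $B\ge0$ at the start of a round. Then the following hold.*

**a.** *Every minimum cut is the cut of a labeling, and $\Phi\le\min F-B$.*

**b.** *$\min\{F(\hat x)-B,\Gamma\}\le\alpha(\Phi+r^2m)$.*

**c.** *The correction step keeps every $g_e$ nonnegative and increases $B$ by at least $\Phi$.*

*Proof.* Each $g_e$ is submodular by Lemma A.1**a**, so Proposition B.1 applies to it. Let $G_e$ be its surrogate.

**Step 1.** The cut of a labeling $x$ has capacity

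$$C(x)=\sum_v\bigl(h_v(x_v)-\min h_v\bigr)+\sum_eG_e(x).$$

Replacing each $G_e$ by $g_e$ in this expression gives $F(x)-B$. All summands are nonnegative, so (6) implies

$$C(x)\le F(x)-B\le\Gamma,\qquad\min\{F(x)-B,\Gamma\}\le\alpha\bigl(C(x)+r^2m\bigr). \tag{9}$$

In particular, a minimum cut has capacity at most $\Gamma$, and no backward arc leaves its source side. For each $v$, that side contains an initial segment of the nodes $(v,1),\dots,(v,n+1)$, including the first and excluding the last. It is therefore the cut of a labeling. By duality, $\Phi=C(\hat x)=\min C$. Parts **a** and **b** now follow from (9).

**Step 2.** Fix a labeling $x$, and let $z_u(x)$ be the indicator that node $u$ lies on its source side. Write $y_{uu'}$ for the flow on an arc $u\to u'$, treating parallel arcs separately. The correction step subtracts the separable function

$$T_e(x)=\sum_{(u\to u')\in\mathcal A_e}y_{uu'}\bigl(z_u(x)-z_{u'}(x)\bigr)$$

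from $g_e$ and adds it to $\sum_vh_v$. Each flow value lies between zero and the capacity of its arc. Hence $T_e\le G_e\le g_e$, and the new residual term is nonnegative.

**Step 3.** Flow conservation gives

$$\sum_{\text{all arcs }u\to u'}y_{uu'}\bigl(z_u(x)-z_{u'}(x)\bigr)=\Phi. \tag{10}$$

The backward arcs contribute at most zero to this sum. The forward arcs of variable $v$ contribute at most $h_v(x_v)-\min h_v$. Thus (10) implies

$$\sum_vh_v(x_v)+\sum_eT_e(x)\ge B+\Phi\qquad\text{for every }x. \tag{11}$$

The left side of (11) is the sum of the new functions $h_v$. Its minimum over $x$ is the new value of $B$. This proves **c**. ∎

## C Multi-resolution scalar quantization

*Proof of Theorem 3.6.* Extend $c$ to $\{0,\dots,N\}^2$ by setting $c(a,b)=0$ for $a>b$. Lemma C.1 below shows that this extension is submodular. With prefix sums of $\pi_i$, $\pi_i\xi_i$ and $\pi_i\xi_i^2$, it can be evaluated in constant time. Indeed, a cell of zero mass has zero cost, and otherwise an optimal codeword is its weighted mean, rounded to a nearest integer if $\mathcal Y=\mathbb Z$.

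Take $t_1,\dots,t_{K-1}$ as variables, each with $N+1$ labels, and keep $t_0=0$ and $t_K=N$ fixed. Set $\Lambda=4RNU^4+1$ and

$$E(t)=\mathcal D(t)+\Lambda\sum_{j=1}^K(t_{j-1}-t_j)_+.$$

This is a sum of at most $3K$ submodular terms of arity at most two, each bounded by $\Lambda N$.

For an ordered sequence $t$, the cells of each resolution partition the atoms and have total distortion at most $4NU^3$. Hence $E(t)=\mathcal D(t)\le\Lambda-1$. Every other sequence has $E(t)\ge\Lambda$. A labeling whose value is less than $\min E+1$ is therefore ordered.

If $\mathcal Y=\mathbb Z$, all terms are integer valued, and Theorem 3.2 gives an exact minimizer. If $\mathcal Y=\mathbb R$, apply Theorem 3.2 to $E/\varepsilon$. The time bounds follow because $\log(\Lambda N)=O(\log(2KNU))$. ∎

**Lemma C.1.** *The extended function $c$ is submodular.*

*Proof.* We first recall the proof of the standard quadrangle inequality

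$$c(a,b)+c(a',b')\le c(a,b')+c(a',b),\qquad a\le a'\le b\le b'. \tag{12}$$

Let $y$ be an optimal codeword for the cell $(a,b']$. If $a'=b$, using $y$ in both cells on the left proves (12). Otherwise, choose an optimal codeword $y'$ for $(a',b]$ in $[\xi_{a'+1},\xi_b]$.

If $y\le y'$, use $y$ for $(a,b]$ and $y'$ for $(a',b']$. Compared with the right side of (12), the only change is that the atoms in $(b,b']$ use $y'$ instead of $y$. These atoms lie to the right of $y'$, so their cost does not increase. If $y>y'$, use $y'$ for $(a,b]$ and $y$ for $(a',b']$, and argue in the same way with the atoms in $(a,a']$.

By telescoping, submodularity follows once we check

$$c(a,b)+c(a+1,b+1)\le c(a,b+1)+c(a+1,b)$$

for all $0\le a,b<N$. For $b\ge a+1$, this is (12). For $b\le a$, the left side is zero and the right side is nonnegative. ∎

## D Convex priors and the lower bound

*Proof of Theorem 3.9.* Extend each $\psi_{uv}$ to a convex function on $[1-n,n-1]$ by linear interpolation. The data terms are submodular by Lemma A.1**a**, and the edge terms by Lemma A.1**b**. Apply Theorem 3.2 with $m=p+q$ and $r=2$. ∎

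*Proof of Proposition 3.3.* Take $m$ variables, each with one unary term. Choose $(v,i)\in[m]\times[n]$ uniformly, set $f_v(i)=-1$, and set all other values to zero. A labeling is optimal exactly when $x_v=i$.

Consider a deterministic algorithm making at most $k$ evaluations. When all answers are zero, it queries at most $k$ pairs $(v,i)$ and outputs a labeling that specifies $m$ pairs. It fails on every instance whose hidden pair is in neither set. Its success probability is therefore at most $(k+m)/(mn)$.

Averaging over the random bits gives the same bound for a randomized algorithm. Success probability $2/3$ thus requires $k\ge2mn/3-m$, which is at least $mn/6$ for $n\ge2$. ∎
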